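\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\title{Short Witnesses for the Traveling Salesman Problem\\with Arbitrary Real Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}{Algorithm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\mathsf{T}}

\begin{document}
\maketitle

\begin{abstract}
We show that a minimum-cost Hamiltonian cycle of an $n$-vertex digraph with
arbitrary real arc costs can be recovered, in deterministic strongly polynomial
time, from $O(n\log\log n)$ bits of advice. Hence a polynomial-time algorithm
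outputs an optimal tour with probability $2^{-O(n\log\log n)}$, however large
the costs are. In particular, the Quasilinear Witness Hypothesis is false.
The decoder computes cheapest regular subgraphs of polylogarithmic degree.
Its analysis rests on a theorem that produces a second Hamiltonian cycle from
a directed expander.
\end{abstract}

\section{Introduction}\label{sec:intro}

An instance of the asymmetric traveling salesman problem (TSP) is a digraph on
$n$ vertices with a real cost on every arc. The task is to find a cheapest
directed Hamiltonian cycle, called a \emph{tour}. Writing down a tour takes
about $n\log n$ bits, although dynamic programming finds the best one in time
$2^{O(n)}$~\cite{Bel62,HK62}. Paturi and Pudl\'ak~\cite{PP10} pointed out that,
even for Hamiltonian path, no polynomial-time algorithm was known to succeed
with probability significantly above $1/n!$. They asked whether such algorithms
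can match the exponential-time ones. Up to randomized preprocessing, success
probability $2^{-b}$ is equivalent to a witness of $b$ bits from which a
solution can be recovered in polynomial time~\cite{AM11,DNS16}.

Aggarwal~\cite{Agg26} obtains witnesses of $\frac12n\log_2n$ bits for
Hamiltonian path by guessing every second vertex and placing the others by a
matching. His \emph{Quasilinear Witness Hypothesis} asserts that $cn\log_2n$
bits are necessary for some $c>0$. Ajaykrishnan E~S, Lokshtanov, Saurabh, and
Xue~\cite{ELSX26} and Koana, Kumabe, and Nederlof~\cite{KKN26} decide
Hamiltonicity in subexponential time, and subexponential time is now known for
TSP with real costs as well~\cite{Real26}. The sparsification in~\cite{ELSX26}
gives witnesses of $O(n\log\log n)$ bits, but their decoder runs in time
$2^{O(n/\log n)}$; see~\cite{Agg26}. For an undirected graph with an
independent set~$R$, Fang, Guo, Lu, and Yao~\cite{FGLY26} prove that every
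optimal tour contains an assignment of $R$ to the other vertices that is
cheapest for its degree sequence. Such an assignment is determined by $O(n)$
bits. It accounts for at most half of the tour, and the proof uses Thomason's
parity theorem~\cite{Tho78}, which is specific to undirected graphs.

We give short witnesses with a polynomial-time decoder for the general weighted
problem. Their length does not depend on the costs. Running times count an
addition, subtraction or comparison of reals as one step. For rational costs
the bit complexity is polynomial in the input length.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that takes an $n$-vertex digraph with real
arc costs and a string of $b(n)=O(n\log\log n)$ advice bits, halts after
$n^{O(1)}$ steps, and outputs a tour or fails. If the digraph has a tour, then
for some advice string the output is a minimum-cost tour. The costs are only
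added, subtracted and compared.
\end{theorem}

Choosing the advice at random has the following effect.

\begin{corollary}\label{cor:opp}
A randomized strongly polynomial algorithm outputs a minimum-cost tour of a
directed or undirected graph, if one exists, with probability
$2^{-O(n\log\log n)}$. The same holds for Hamiltonian paths. In particular, the
Quasilinear Witness Hypothesis is false.
\end{corollary}

We do not reach probability $2^{-O(n)}$, and that form of the question
in~\cite{PP10} remains open. Our proof gives $b(n)=4002\,n\log_2\log_2n+O(n)$;
the constant has not been optimized.

\subsection{Overview}

Let $H$ be the optimal tour. We first take the digraph to be complete and the
costs to be generic, and return to general inputs in Section~\ref{sec:general}.

\paragraph{Cheapest factors and optimal tours.}
The decoder knows a set $I$ of tails and the set $J=H(I)$ of their successors,
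but not the bijection between them. It computes the cheapest $K$-regular
subgraph $B$ of $I\times J$, where $K$ is polylogarithmic. Any tour obtained by
trading arcs of $H\setminus B$ for arcs of~$B$ would be cheaper than~$H$
(Lemma~\ref{lem:exchange}). Playing optimality against a theorem on second
Hamiltonian cycles in this way is the technique of~\cite{FGLY26}. Here it shows
that either $H$ has many arcs in~$B$, or $B$ has a sparse balanced cut that $H$
does not cross (Theorem~\ref{thm:dichotomy}).

\paragraph{Constructing a second tour.}
The theorem we need says that an expanding set of extra arcs always creates a
second tour (Theorem~\ref{thm:second}). We place short intervals of $H$ side by
side, so that the extra arcs permute them in successive layers. We then build
switches, each of which can insert a $3$-cycle without any other effect, and
set them so that the result is a single cycle. The switches are relatives of
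the comparator gadgets in~\cite{HMMP23,DMMPS24}, and together they act like a
Hamilton router~\cite{Muy26}. See~\cite{BJ26} for Hamiltonicity of undirected
regular expanders in a similar range of degrees. Our graph is directed and
irregular, so we give a complete proof.

\paragraph{The recursive decoder.}
An arc of $H$ that lies in~$B$ costs $O(\log\log n)$ bits to name. A cut splits
the problem in two, as in the algorithm of Gurevich and Shelah~\cite{GS87}.
Because the cut is sparse, it costs $O(1/\log n)$ bits per vertex instead of
one, so all cuts together cost $O(n)$ bits (Section~\ref{sec:decode}). Progress
is measured only by the sizes of the pieces. This is why no scaling or rounding
of the costs is needed.

\section{The combinatorics of factors}\label{sec:factors}

In Sections~\ref{sec:factors}--\ref{sec:decode}, $V$ is a set of $n$ vertices
and $n$ exceeds a suitable absolute constant. Every pair in $V\times V$, loops
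included, is an arc. The costs $w$ lie in a totally ordered abelian group and
are \emph{generic}: different sets of arcs have different total costs. A tour
is a cyclic permutation of~$V$, identified with its set of arcs, and $H$ is the
cheapest tour. Put
\[
\lambda=\lceil\log_2n\rceil,\qquad \phi=\lambda^{-2},\qquad K=\lambda^{4000}.
\]

\subsection{Pieces, factors, and expanders}

\begin{definition}
A \emph{piece} is a pair $(I,J)$ with $I\subseteq V$ and $J=H(I)$. Its
\emph{size} is $|I|$. A \emph{factor} of the piece is a subset of $I\times J$
in which every element of $I$ is the tail of exactly $K$ arcs and every element
of $J$ is the head of exactly $K$ arcs.
\end{definition}

A piece of size more than $K$ has a unique cheapest factor. We view it as a
bipartite graph on disjoint copies of $I$ and~$J$.

\begin{lemma}\label{lem:exchange}
Let $B$ be the cheapest factor of a piece $(I,J)$. No tour $H'\ne H$ satisfies
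both $H'\setminus H\subseteq B$ and $H\setminus H'\subseteq(I\times J)\setminus B$.
\end{lemma}
\begin{proof}
The nonempty matchings $H'\setminus H$ and $H\setminus H'$ have the same tails
and the same heads. Replacing the first by the second in~$B$ gives another
factor, so $w(H\setminus H')>w(H'\setminus H)$. Then $w(H')<w(H)$, a
contradiction.
\end{proof}

A \emph{weighted digraph} on $X$ is a function $f\colon X\times X\to[0,\infty)$
that vanishes on the diagonal. We write $f(S,S')$ for its sum over
$S\times S'$, and identify a simple digraph with the indicator of its arcs.
We call $f$ a \emph{circulation} if $f(x,X)=f(X,x)$ for all~$x$.

\begin{definition}
A weighted digraph $f$ on $X$, with $|X|\ge2$, is an
\emph{$(\alpha,\beta)$-expander} if $f(x,X)\le\alpha$ and $f(X,x)\le\alpha$ for
all $x$, and
\[
f(S,X\setminus S)\ge\alpha\beta\min\{|S|,|X\setminus S|\}
\qquad\text{for all }S\subseteq X.
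\]
\end{definition}

The following theorem is proved in Section~\ref{sec:second}.

\begin{theorem}\label{thm:second}
Let $N\le n$, and let $D$ be a simple digraph on $\Z_N$ that is a
$(K,\phi)$-expander. There is a permutation $\pi\ne\mathrm{id}$ of $\Z_N$ such
that $(x,\pi(x))\in D$ whenever $\pi(x)\ne x$, and $x\mapsto\pi(x)+1$ is an
$N$-cycle.
\end{theorem}

\subsection{Cheapest factors and optimal tours}

\begin{theorem}\label{thm:dichotomy}
Let $B$ be the cheapest factor of a piece $(I,J)$ of size $s>K$. At least one
of the following holds.
\begin{enumerate}
\item[(a)] At least $\phi s$ arcs of $H$ belong to~$B$.
\item[(b)] There is $I_1\subseteq I$ with $s/4\le|I_1|\le3s/4$ such that at
most $4\phi Ks$ arcs of $B$ have exactly one of the following two properties:
the tail is in~$I_1$; the head is in~$H(I_1)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $D$ be the digraph on $I$ with an arc $(x,y)$ whenever $(x,H(y))\in B$. All
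its in- and out-degrees equal~$K$. Let $O$ be the set of vertices with a loop,
that is, with $(x,H(x))\in B$. Suppose that (a) fails, so $|O|<\phi s$.

We claim that $D[X]$ is not a $(K,\phi)$-expander for any
$X\subseteq I\setminus O$. Otherwise identify $X$ with $\Z_N$ in the order in
which $H$ visits it, and take $\pi$ from Theorem~\ref{thm:second}. Put
$H'(x)=H(\pi(x))$ for $x\in X$ and $H'(x)=H(x)$ for $x\notin X$. Starting from
$x\in X$, the next vertex of $X$ reached by $H'$ is $\pi(x)+1$, and these walks
together cover~$V$. So $H'$ is a tour other than~$H$. Its new arcs lie in~$B$.
The arcs it drops have tails in~$X$, so they lie in $(I\times J)\setminus B$.
This contradicts Lemma~\ref{lem:exchange}.

Now peel off sparse cuts, as is usual in expander decompositions~\cite{KVV04}.
Start with $X=I\setminus O$ and $U=W=\emptyset$. While $|U|<s/4$ and $|W|<s/4$,
we have $|X|\ge2$, so the claim gives $S\subseteq X$ with
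\[
D(S,X\setminus S)<\phi K\min\{|S|,|X\setminus S|\}.
\]
If $|S|\le|X\setminus S|$, move $S$ from $X$ to~$U$. Otherwise move
$X\setminus S$ from $X$ to~$W$.

At the end, every arc from $U$ to $X\cup W$, or from $X$ to~$W$, was counted in
the step that first removed one of its ends. There are therefore at most
$\phi Ks$ such arcs. Let $I_1$ be whichever of $U$ and $W$ reached size $s/4$.
Each step moves at most $s/2$ vertices, so $|I_1|\le3s/4$. If $I_1=U$, at most
$\phi Ks+K|O|\le2\phi Ks$ arcs leave $I_1$. If $I_1=W$, at most that many enter
it. Since $D$ is regular, equally many arcs cross in the two directions. This
gives~(b).
\end{proof}

\subsection{Describing a sparse cut}

The next lemma uses the sampling idea of Arora, Karger, and
Karpinski~\cite{AKK99}.

\begin{lemma}\label{lem:cut}
Let $B$ be a $K$-regular simple graph on $2s$ vertices, where $K<s\le n$. Every
two-coloring with at most $4\phi Ks$ bichromatic edges has a description of
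$O(s/\lambda)$ bits from which, given~$B$, it can be recovered in polynomial
time.
\end{lemma}
\begin{proof}
Draw a list of $r=\lceil(2s/K)\ln(2s)\rceil$ independent uniform vertices and
record their colors. Predict for each vertex the color of its first neighbor in
the list, or color $0$ if it has none there. A given vertex has no neighbor in
the list with probability at most $(1-K/(2s))^r\le1/(2s)$. Otherwise its first
neighbor is uniform among its $K$ neighbors. The expected number of wrong
predictions is thus at most $1+8\phi s$.

Fix a list that achieves this bound, and append the list of wrongly predicted
vertices. As $s>K$, both lists have length $O(\phi s)$. Each entry, and each of
the two lengths, takes $O(\lambda)$ bits.
\end{proof}

\section{Construction of a second tour}\label{sec:second}

In this section $D$ is as in Theorem~\ref{thm:second}. A vertex of $D$ has at
least $\phi K$ out-neighbors, so $N>\phi K$. Put
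\[
q=\lambda^{50},\qquad L=q^{18}=\lambda^{900}.
\]

\subsection{Lanes and layers}

We use three standard results.

\emph{Hoffman's theorem}~\cite{Hof60}: if $f^-\le f^+$ are weighted digraphs
and $f^-(X\setminus S,S)\le f^+(S,X\setminus S)$ for every~$S$, then some
circulation lies between $f^-$ and~$f^+$.

\emph{Cheeger's inequality}~\cite{SJ89}: let $a$ be a symmetric nonnegative
matrix on $X$ with positive row sums~$d$. If
$a(S,X\setminus S)\ge h\min\{d(S),d(X\setminus S)\}$ for every~$S$, then the
second largest eigenvalue of $(a_{xy}/\sqrt{d_xd_y})$ is at most $1-h^2/2$.

\emph{The matrix Bernstein inequality}~\cite{Tro12}: let $E_i$ be independent
symmetric $N\times N$ random matrices with mean zero, $\|E_i\|\le R$, and
$\|\sum_i\mathbb E E_i^2\|\le v$. The largest eigenvalue of $\sum_iE_i$ exceeds
$t$ with probability at most $N\exp(-t^2/(2v+2Rt/3))$.

\begin{lemma}\label{lem:circulation}
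For every $(\alpha,\beta)$-expander $f$ there is a circulation $f'\le f$ that
is an $(\alpha,\beta^2)$-expander.
\end{lemma}
\begin{proof}
We have $\beta f(X\setminus S,S)\le\alpha\beta\min\{|S|,|X\setminus S|\}\le
f(S,X\setminus S)$. By Hoffman's theorem, some circulation satisfies
$\beta f\le f'\le f$.
\end{proof}

\begin{proposition}\label{prop:layers}
There are $m\ge2$ points $s_1,\ldots,s_m\in\Z_N$, listed in cyclic order, whose
intervals $\{s_i+1,\ldots,s_i+L\}$ are disjoint, and doubly stochastic
$m\times m$ matrices $P_1,\ldots,P_L$, with the following properties.
\begin{enumerate}
\item[(i)] If $i\ne j$ and $P_t(i,j)>0$, then $(s_i+t,s_j+t)\in D$.
\item[(ii)] Every off-diagonal entry of every $P_t$ is at most $q^{-8}$.
\item[(iii)] Every product of at least $q$ of these matrices, with repetitions
allowed, has all its entries in $[1/(2m),2/m]$.
\end{enumerate}
\end{proposition}
\begin{proof}
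By Lemma~\ref{lem:circulation} there is a circulation $f\le D$ that is a
$(K,\phi^2)$-expander. Its degrees $d_x=f(x,\Z_N)$ lie in $[\phi^2K,K]$. Let
$a=(f+f^\tr)/2$ and $A=(a_{xy}/\sqrt{d_xd_y})$, and put
\[
\gamma=\phi^4/2,\qquad \delta=\gamma/8,\qquad p=\lambda^{-910},\qquad
R=(\phi^2K)^{-1/2}.
\]
The unit vector $u$ proportional to $\sqrt d$ is an eigenvector of $A$ with
eigenvalue~$1$. By Cheeger's inequality with $h=\phi^2$, all other eigenvalues
are at most $1-\gamma$. Let $M$ be the positive part of $A-uu^\tr$. Then
$A\preceq uu^\tr+M$, $0\preceq M\preceq(1-\gamma)I$, and $M^2\preceq A^2$.
Since $a_{xy}\le1$,
\[
M_{xx}^2\le(M^2)_{xx}\le(A^2)_{xx}=\sum_y\frac{a_{xy}^2}{d_xd_y}\le R^2.
\]

\emph{Choosing the points.}
Let $Z\subseteq\Z_N$ contain each point independently with probability~$p$. Let
$Z'$ consist of those $s\in Z$ for which none of $s-1,\ldots,s-L+1$ lies
in~$Z$, and put $Y_t=Z'+t$. We claim that, with positive probability, for all
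$1\le t\le L$ and $x\in\Z_N$,
\begin{gather}
\|M[Y_t]\|\le p(1-\gamma+\delta),\label{eq:norm}\\
f(x,Y_t),\ f(Y_t,x)\in[(1-\delta)pd_x,(1+\delta)pd_x],\label{eq:degrees}
\end{gather}
where $M[Y]$ denotes the principal submatrix on~$Y$.

For~\eqref{eq:norm}, we sample rank-one matrices as in~\cite{RV07}. Let $v_x$
be column $x$ of $M^{1/2}$, so that $\|v_x\|^2=M_{xx}\le R$. The matrix
$M[Z+t]$ has the same nonzero eigenvalues as $\sum_{x\in Z+t}v_xv_x^\tr$. This
is a sum of independent terms with mean $pM$, and its centered terms satisfy
the hypothesis of the matrix Bernstein inequality with $v=pR$. So its norm
exceeds $p(1-\gamma)+\delta p$ with probability at most
$n\exp(-\delta^2p/(3R))$. Finally, $M[Y_t]$ is a principal submatrix of
$M[Z+t]$.

For~\eqref{eq:degrees}, write $f(x,Y_t)=\sum_sf(x,s+t)\eta_s$, where $\eta_s$
is the indicator of $s\in Z'$. As $pL\le\delta/2$, the mean of $\eta_s$ lies in
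$[(1-\delta/2)p,p]$. Partition $\Z_N$ greedily into at most $2L$ classes, each
consisting of points at cyclic distance at least $L$ from one another. Within a
class the $\eta_s$ are independent, and $\sum_sf(x,s+t)^2\le d_x$. By
Hoeffding's inequality, the contribution of a class differs from its mean by
more than $\delta pd_x/(4L)$ with probability at most
$2\exp(-\delta^2p^2d_x/(8L^2))$. If no class does so, the required bound holds.
The same argument applies to $f(Y_t,x)$.

We have $\delta^2p/(3R)=\lambda^{1072}/768$ and
$\delta^2p^2d_x/(8L^2)\ge\lambda^{360}/2^{11}$. There are $O(n^3)$ events in
all, so a union bound proves the claim. Fix such a set
$Z'=\{s_1,\ldots,s_m\}$. Its intervals are disjoint by construction, and
$m\ge(1-\delta)p\phi^2K\ge2$ by~\eqref{eq:degrees}.

\emph{Expansion in a layer.}
Split $Y=Y_t$ into nonempty sets $S$ and $S'$, and let
$\nu=\min\{d(S),d(S')\}$. Put $g=\one_S-(d(S)/d(Y))\one_Y$. Then
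$\sum_xd_xg_x=0$ and $\sum_xd_xg_x^2=d(S)d(S')/d(Y)\ge\nu/2$. The vector
$(\sqrt{d_x}\,g_x)$ is orthogonal to $u$ and supported on~$Y$, so
\eqref{eq:norm} and~\eqref{eq:degrees} give
\[
a(S,S')=\sum_{x\in Y}a(x,Y)g_x^2-\sum_{x,y\in Y}a_{xy}g_xg_y
\ge p(\gamma-2\delta)\sum_xd_xg_x^2\ge\tfrac38p\gamma\nu.
\]
The difference $f(S,S')-f(S',S)$ equals both $f(S,Y)-f(Y,S)$ and
$f(Y,S')-f(S',Y)$. By~\eqref{eq:degrees}, its absolute value is at most
$2\delta p\nu$. Hence $f(S,S')\ge p\gamma\nu/4$. It follows that the
restriction of $f$ to $Y_t$ is a $(2pK,\psi)$-expander, where
$\psi=\gamma\phi^2/8=\lambda^{-12}/16$.

\emph{The matrices.}
Lemma~\ref{lem:circulation} gives a circulation $f_t\le f$ on $Y_t$ that is a
$(2pK,\psi^2)$-expander. For $i\ne j$ put $P_t(i,j)=f_t(s_i+t,s_j+t)/(4pK)$,
and fill the diagonal so that $P_t$ is doubly stochastic. Properties (i) and
(ii) follow.

The diagonal entries are at least $1/2$, so $P_t=(I+P')/2$ with $P'$ doubly
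stochastic. As $\|P'\|\le1$, we get $\|P_tz\|^2\le z^\tr P_tz$ for every~$z$.
Apply Cheeger's inequality to $(P_t+P_t^\tr)/2$ with $h=\psi^2/2$. It gives
$\|P_tz\|^2\le(1-\psi^4/8)\|z\|^2$ for $z\perp\one$. So a product of at least
$q$ factors differs from the matrix with all entries $1/m$ by at most
\[
\exp(-q\psi^4/16)=\exp(-\lambda^2/2^{20})\le1/(2n)
\]
in operator norm. This proves~(iii).
\end{proof}

We call the elements of $[m]$ \emph{lanes} and the indices $t$ \emph{layers}.
A permutation $\pi$ of the lanes is \emph{allowed} in layer $t$ if
$P_t(i,\pi(i))>0$ whenever $\pi(i)\ne i$. A \emph{schedule} on an interval of
layers chooses an allowed permutation in each of them. Its \emph{effect} is the
composition of these permutations, with earlier layers acting first. Its
\emph{support} is the set of lanes moved by at least one of them. Schedules
with disjoint supports can be run simultaneously, and then their effects
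multiply.

\subsection{Moving one lane}

Call a matrix \emph{$j$-short} if it is a convex combination of products of at
most $j$ factors, each of the form $P_t$ or $P_t^\tr$. It is then doubly
stochastic, and its off-diagonal entries are at most $jq^{-8}$. Indeed, by~(ii),
multiplying a stochastic matrix on the right by one such factor increases each
entry by at most~$q^{-8}$. Comparing this bound with (iii) shows that
\begin{equation}\label{eq:m}
m\ge q^7/2.
\end{equation}

Let $R_1,\ldots,R_{2q}$ be chosen among the~$P_t$. The \emph{bridge} from $x$
to $y$ is the random walk $v_0=x,v_1,\ldots,v_{2q}=y$ whose probability is
$\prod_iR_i(v_{i-1},v_i)/(R_1\cdots R_{2q})(x,y)$. Put $U_i=R_1\cdots R_i$ for
$i\le q$ and $U_i=(R_{i+1}\cdots R_{2q})^\tr$ for $i>q$. By~(iii),
\begin{equation}\label{eq:bridge}
\Pr[v_i=z]=\frac{(R_1\cdots R_i)(x,z)\,(R_{i+1}\cdots R_{2q})(z,y)}
{(R_1\cdots R_{2q})(x,y)}\le4\bigl(U_i(x,z)+U_i(y,z)\bigr).
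\end{equation}
The average $U$ of the $U_i$ is $q$-short and does not depend on $x$ or~$y$.
Summing over~$i$,
\begin{equation}\label{eq:visit}
\Pr[\text{the bridge visits }z]\le12q\bigl(U(x,z)+U(y,z)\bigr).
\end{equation}

A \emph{block} is an interval of $2q$ layers.

\begin{lemma}\label{lem:transport}
For every block and every set $F$ of lanes there is a set $F^*\supseteq F$ with
$|F^*|\le800q^2|F|$ and the following property. Let $x,y\notin F^*$, and let
$Z$ be a set of at most $q^2$ lanes other than $x$ and~$y$. Then some schedule
on the block has an effect that sends $x$ to~$y$, and its support avoids
$F\cup Z$ and has size at most~$5q^2$.
\end{lemma}
\begin{proof}
Let $R_1,\ldots,R_{2q}$ be the matrices of the block, and draw the bridge
$v_0,\ldots,v_{2q}$ from $x$ to~$y$. If $v_{i-1}=v_i$, use the identity in the
$i$th layer. Otherwise draw a second bridge, from $v_i$ to $v_{i-1}$, with all
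its matrices equal to~$R_i$. It contains a simple path from $v_i$ to $v_{i-1}$.
Together with the step from $v_{i-1}$ to~$v_i$, this path forms an allowed
cycle, which we use in the $i$th layer. The resulting schedule sends $x$
to~$y$, and its support has at most $2q(2q+1)\le5q^2$ lanes.

Let $U^{(i)}$ be the matrix in~\eqref{eq:visit} for the second bridge in the
$i$th layer. By \eqref{eq:bridge} and~\eqref{eq:visit}, a lane $z$ lies in the
support with probability at most
\[
\sum_{i=1}^{2q}\ \sum_{j\in\{i-1,i\}}48q\bigl((U_jU^{(i)})(x,z)+(U_jU^{(i)})(y,z)\bigr)
=192q^2\bigl(Q(x,z)+Q(y,z)\bigr),
\]
where $Q$ is $2q$-short and depends only on the block. Let $F^*$ consist of $F$
and the lanes $x$ with $192q^2Q(x,F)>1/4$. The columns of $Q$ sum to one, so
$|F^*|\le(1+768q^2)|F|$. For $x,y\notin F^*$, the support meets $F$ with
probability at most~$1/2$. It meets $Z$ with probability at most
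$q^2\cdot192q^2\cdot4q^{-7}<1/2$.
\end{proof}

\begin{lemma}\label{lem:cycles}
Every layer $t$ allows at least $m/q^4$ disjoint cycles of a common length
$\ell_t\in\{2,\ldots,2q\}$.
\end{lemma}
\begin{proof}
Take a maximal family of disjoint allowed cycles with lengths in this range,
and let $F$ be their union. Choose a uniform lane $x$ and the bridge from $x$
to $x$ with all matrices equal to~$P_t$. Since
$P_t(x,x)^q\le P_t^q(x,x)\le2/m$, the bridge is constant with probability at
most $8/m\le1/2$. By~\eqref{eq:visit}, it meets $F$ with probability at most
$24q|F|/m$. A nonconstant closed walk avoiding $F$ would contain a further
cycle, so $|F|\ge m/(48q)$. The family thus has at least $m/(96q^2)$ cycles,
and at least $m/(192q^3)\ge m/q^4$ of them have the same length.
\end{proof}

\subsection{Switches}

A \emph{window} is an interval of $9q^3$ layers. The next lemma uses the
classical fact that two permutations whose supports share exactly one point
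have a $3$-cycle as their commutator.

\begin{lemma}\label{lem:switches}
Fix a window and a set $A$ of at least three lanes, and let
$r=\lceil|A|/q^{12}\rceil$. There are a permutation $u$ and $3$-cycles
$\kappa_1,\ldots,\kappa_r$ on disjoint triples in $A$ such that, for every
$\epsilon\in\{0,1\}^r$, the permutation
$u\kappa_1^{\epsilon_1}\cdots\kappa_r^{\epsilon_r}$ is the effect of a schedule
on the window with nonempty support.
\end{lemma}
\begin{proof}
The window contains $2q$ disjoint \emph{segments}, each made of $2q$ blocks
followed by one more layer. Two of these final layers, say $t<t'$, have
$\ell_t=\ell_{t'}=\ell$. We use only their two segments.

A \emph{switch} is a pair of schedules with effects $u'$ and $u'\kappa$, where
$\kappa$ is a $3$-cycle on lanes of $A$ that lie in the supports of both. Its
support is the union of the two supports. It suffices to build $r$ switches
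with disjoint supports, and we shall keep each support of size at most $11q^3$.

Suppose that $j<r$ switches have been built, and let $F$ be the union of their
supports. Let $F^*$ be the union of the sets given by Lemma~\ref{lem:transport}
for the $4q$ blocks of the two segments. Then
\[
|F^*|\le4q\cdot800q^2\cdot11q^3j\le q^7j\le|A|/q^5.
\]
If $j=0$ then $F^*$ is empty, and if $j\ge1$ then $|A|>q^{12}$. In both cases
there are three lanes $x_1,x_2,x_3\in A\setminus F^*$. By
Lemma~\ref{lem:cycles} and~\eqref{eq:m}, each of the layers $t,t'$ allows at
least $m/q^4-m/q^5\ge q^3/4$ disjoint $\ell$-cycles that avoid~$F^*$. So we can
choose an $\ell$-cycle $g$ allowed in layer~$t$, an $\ell$-cycle $g'$ allowed
in layer~$t'$, and one more lane~$a$, all avoiding $F^*$, each other, and
the~$x_i$.

Let $b$ be a lane moved by~$g$, and put $c=g^{-1}(b)$, $\tau=(a\ b)$, and
$h=\tau g^{-1}\tau$. Then $h$ is an $\ell$-cycle, and $hg=(a\ b)(a\ c)$ is a
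$3$-cycle on $\{a,b,c\}$.

A bijection between two disjoint sets of at most $2q$ lanes outside $F^*$ can
be realized on the blocks of a segment while avoiding~$F$. To do so, apply
Lemma~\ref{lem:transport} to one pair per block, with $Z$ the set of all the
other sources and targets. In the first segment, realize in this way an effect
$v_1$ that sends $x_1,x_2,x_3$ to $a,b,c$. In the second segment, write
$h=(y_1\ \cdots\ y_\ell)$ and $g'=(y'_1\ \cdots\ y'_\ell)$, and realize an
effect $v_2$ that sends each $y_i$ to~$y'_i$. Thus $g'v_2=v_2h$.

With the identity in layers $t$ and~$t'$, the total effect is $v_2v_1$. With
$g$ and $g'$ in these layers, it is
\[
g'v_2gv_1=v_2hgv_1=v_2v_1\cdot(v_1^{-1}hg\,v_1),
\]
and the last factor is a $3$-cycle on $\{x_1,x_2,x_3\}$. Every lane moved by
$g$ or $g'$ is a source or a target of one of the at most $2q+3$ applications
of Lemma~\ref{lem:transport}. So the new switch avoids~$F$, and its support has
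size at most $(2q+3)\cdot5q^2\le11q^3$.
\end{proof}

\subsection{Closing the cycle}

\begin{lemma}\label{lem:merge}
Let $\rho$ be a permutation of an $m$-element set with sign $(-1)^{m-1}$, where
$m\ge2$. Let $\kappa_1,\ldots,\kappa_{m-2}$ be $3$-cycles such that each
$\kappa_i$ moves a point $x_i$ that is fixed by all later ones. Then
$\kappa_{m-2}^{\epsilon_{m-2}}\cdots\kappa_1^{\epsilon_1}\rho$ is an $m$-cycle
for some $\epsilon\in\{0,1\}^{m-2}$.
\end{lemma}
\begin{proof}
For $m=2$ an odd permutation is a $2$-cycle. For $m>2$, choose $\epsilon_1$ so
that $\rho_1=\kappa_1^{\epsilon_1}\rho$ moves~$x_1$. Let $\rho'$ be obtained by
deleting $x_1$ from its cycle in~$\rho_1$. It has sign $(-1)^{m-2}$. If $\zeta$
fixes~$x_1$, then $\zeta\rho_1$ moves~$x_1$, and deleting $x_1$ from it gives
$\zeta\rho'$. So $\zeta\rho_1$ is an $m$-cycle exactly when $\zeta\rho'$ is an
$(m-1)$-cycle. Now apply induction to $\rho'$ and
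$\kappa_2,\ldots,\kappa_{m-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
Take $q^{13}$ consecutive windows, which occupy $9q^{16}$ layers. If one of the
last $9q^{16}$ layers allows an odd permutation, place the windows at the
beginning and keep that layer in reserve. Otherwise place them at the end,
where all allowed permutations are even.

Put $A_0=[m]$ and $e_0=\mathrm{id}$. As long as $|A_{j-1}|\ge3$, apply
Lemma~\ref{lem:switches} in the $j$th window to the set $e_{j-1}(A_{j-1})$.
Call the resulting permutation $u_j$ and put $e_j=u_je_{j-1}$. Replace each
resulting $3$-cycle $\kappa$ by $e_{j-1}^{-1}\kappa e_{j-1}$. These conjugates
act on disjoint triples in $A_{j-1}$. Remove one point of each triple to
get~$A_j$.

We have $2\le|A_j|\le(1-q^{-12})|A_{j-1}|$ and $m<e^q$. So the process stops
after $k\le q^{13}$ windows with $|A_k|=2$. List the $m-2$ conjugated
$3$-cycles as $\kappa_1,\ldots,\kappa_{m-2}$ in the order of their windows.
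They satisfy the hypothesis of Lemma~\ref{lem:merge}, with the removed points
as the~$x_i$. For every~$\epsilon$, the permutation
$e_k\kappa_{m-2}^{\epsilon_{m-2}}\cdots\kappa_1^{\epsilon_1}$ is the effect of
a schedule with nonempty support.

If $e_k$ is odd, we have a reserved layer, and we let $o$ be an odd permutation
allowed there. Otherwise let $o=\mathrm{id}$. Let $\sigma$ be the cycle
$i\mapsto i+1$ on the lanes. Apply Lemma~\ref{lem:merge} to $\rho=\sigma oe_k$,
and use that $\zeta\rho$ and $\rho\zeta$ are conjugate. We obtain a schedule
$\pi_1,\ldots,\pi_L$ with nonempty support whose effect $\theta$ makes
$\sigma\theta$ an $m$-cycle.

Define $\pi(s_i+t)=s_{\pi_t(i)}+t$ for $1\le t\le L$, and let $\pi$ fix all
other points of~$\Z_N$. Then $\pi\ne\mathrm{id}$, and it moves points only
along arcs of $D$ by Proposition~\ref{prop:layers}(i). The map
$x\mapsto\pi(x)+1$ takes $s_i+1$ to $s_{\theta(i)}+L+1$ in $L$ steps, and then
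runs through fixed points of $\pi$ to $s_{\sigma\theta(i)}+1$. These $m$ walks
cover~$\Z_N$, so the map is an $N$-cycle.
\end{proof}

\section{Recursive decoding}\label{sec:decode}

The decoder reads its advice from left to right. It starts with $I=J=V$.

\begin{algorithm}[Decoding a piece]\label{alg:decode}
Given $I,J\subseteq V$ of the same size~$s$, do the following.
\begin{enumerate}
\item If $s\le K$, read for each $x\in I$ the index in $J$ of its successor,
output these arcs, and return.
\item Compute the cheapest factor $B$ of $I\times J$, and read one bit.
\item If the bit is $0$, read the lexicographic rank of a set of
$\lceil\phi s\rceil$ arcs of~$B$. Output these arcs, delete their tails from
$I$ and their heads from~$J$, and recurse on what remains.
\item If the bit is $1$, read a two-coloring of $B$ encoded as in
Lemma~\ref{lem:cut}, and recurse on each color class.
\end{enumerate}
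The algorithm fails if the advice is malformed or runs out, or if the arcs in
step~3 do not form a matching. It also fails in step~4 unless each color class
has equally many tails and heads, and this number lies in $[s/4,3s/4]$.
\end{algorithm}

\begin{proposition}\label{prop:generic}
Algorithm~\ref{alg:decode} halts after $n^{O(1)}$ steps on every advice string.
On some string of at most $n\log_2(eK/\phi)+O(n)$ bits, it outputs exactly the
arcs of~$H$.
\end{proposition}
\begin{proof}
Every call removes a tail or splits its set of tails into two nonempty parts,
so there are $O(n)$ calls. The cheapest factor is a minimum-cost flow of value
$Ks\le n^2$ in which the arcs of $I\times J$ have capacity one. Successive
shortest paths, computed by Bellman--Ford, find it with polynomially many
additions, subtractions and comparisons. The remaining steps do not involve
the costs and take polynomial time.

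We choose the advice so that every call is made on a piece. In step~1, give the
successors in~$H$. In case (a) of Theorem~\ref{thm:dichotomy}, use step~3 with
$t=\lceil\phi s\rceil$ arcs of $H\cap B$. Otherwise use step~4, with
$I_1\cup H(I_1)$ as one color class.

Step~1 uses $\lceil\log_2K\rceil$ bits per arc. A call that uses step~3 reads
\[
1+\Bigl\lceil\log_2\binom{Ks}{t}\Bigr\rceil\le2+t\log_2(eK/\phi)
\]
bits and outputs $t$ arcs. Every arc of $H$ is output once, so these two steps
use at most $n\log_2(eK/\phi)+2n$ bits in total. A call that uses step~4 reads
$O(1/\lambda)$ bits per tail. It shrinks the piece containing any given tail by
a factor of at least $4/3$, so each tail takes part in at most $3\lambda$ such
calls. All cuts together therefore use $O(n)$ bits.
\end{proof}

\section{Arbitrary costs and arcs}\label{sec:general}

It remains to treat missing arcs and ties. We use the lexicographic costs
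of~\cite[Section~5]{FGLY26}. Let $G=(V,E)$ be the input. Number the pairs in
$V\times V$ by distinct integers $\iota(e)\in\{1,\ldots,n^2\}$, and put
\[
\widetilde w_e=
\begin{cases}
(0,w_e,2^{\iota(e)}),&e\in E,\\
(1,0,2^{\iota(e)}),&e\notin E,
\end{cases}
\]
in the lexicographically ordered group $\Z\times\mathbb R\times\Z$. The last
coordinate of a sum determines the set of arcs being summed, so these costs are
generic. If $G$ has a tour, then the cheapest tour under $\widetilde w$ lies
in~$G$ and has minimum cost under~$w$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $n$ is below the constant fixed in Section~\ref{sec:factors}, let the advice
list the tour. Otherwise run Algorithm~\ref{alg:decode} with the
costs~$\widetilde w$, ignoring any unread advice. Output the result if it is a
tour of~$G$, and fail if it is not. By Proposition~\ref{prop:generic}, the
advice length can be taken to be
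\[
b(n)=n\log_2(eK/\phi)+O(n)=4002\,n\log_2\log_2n+O(n).
\]
Every triple that the algorithm computes is a signed sum of polynomially many
costs. Its integer coordinates thus have polynomial length, and so does its
middle coordinate when the input is rational.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:opp}]
A uniformly random string of $b(n)$ bits is good advice with probability at
least $2^{-b(n)}$. For an undirected graph, replace each edge by two opposite
arcs of the same cost. For Hamiltonian paths, add one vertex joined in both
directions to all others at cost zero. Finally, $b(n+1)<cn\log_2n$ for every
fixed $c>0$ and all large~$n$, which contradicts the Quasilinear Witness
Hypothesis.
\end{proof}

\paragraph{AI use.} An AI system produced the proofs and the text of this
paper. No step depends on a computer calculation.

\end{document}
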